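\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\sA}{\mathscr A}
\newcommand{\sP}{\mathscr P}
\newcommand{\sF}{\mathscr F}
\newcommand{\Kin}{\mathsf K}
\newcommand{\Pot}{\mathsf V}
\newcommand{\Num}{\mathsf N}
\newcommand{\cs}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\vp}{\varphi}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\supp}{supp}

\title[Resonances of the $\sP(\vp)_2$ model]{The $\sP(\vp)_2$ Model on de Sitter Space:\\
Resonances and the Representation of the Lorentz Group}
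\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\sP(\vp)_2$ model on two-dimensional de Sitter space goes back to Figari, H\o egh-Krohn and Nappi. Barata, J\"akel and Mund showed that it carries a unitary representation $U$ of $SO_0(1,2)$. For every polynomial of degree at least four which is bounded from below, with no restriction on the mass or the coupling, we prove that
\begin{itemize}
\item[$i.)$] late-time correlations have an asymptotic expansion, to all orders, in a discrete set of exponentially decaying \emph{quasinormal modes};
\item[$ii.)$] every normal state returns to the vacuum, in norm on the local algebras of the expanding region;
\item[$iii.)$] $U$ is the direct sum of \emph{finitely many} irreducible representations and infinitely many copies of the regular representation. In particular, it has a spectral gap.
\end{itemize}
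\end{abstract}

\maketitle

\section*{Preface}

The model was introduced in \cite{FHN}. Barata, J\"akel and Mund \cite{BJM} realised its vacuum and its representation of the Lorentz group on the Fock space of the free field; for the Haag--Kastler axioms see also \cite{JM}. These works leave open which irreducible representations occur and how fast correlations decay. The general theory of Borchers and Buchholz \cite{BB} yields mixing, but no rate.

Order by order in perturbation theory, exponential decay (the quantum cosmic no-hair theorem) was established by Hollands \cite{Ho} and by Marolf and Morrison \cite{MM}. Hollands asked for an extension to the non-perturbative two-dimensional models. Perturbative and large-$N$ computations suggest moreover that the decay exponents of an interacting field form a discrete set \cite{MR,DGK}. Penedones, Salehi Vaziri and Sun \cite{PSS} found that, in two dimensions, free massive theories and non-chiral conformal theories contain finitely many complementary series representations, and all principal and discrete series with infinite multiplicity. They expected the same for generic interacting theories. We prove exponential decay, discreteness of the exponents and this structure of the Hilbert space for all interacting $\sP(\vp)_2$ models.

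The proof compares two measures for the size of an excitation in a region which extends beyond the horizon: its energy, and the least $\Lambda$ such that it is dominated by $\e^\Lambda$ times the vacuum state. The second quantity never increases in time. For large excitations the two are comparable, and the red shift reduces the energy by a fixed factor. As a result, the time evolution becomes a compact operator.

Several ideas are borrowed. Red-shift estimates on regions extending beyond a horizon are familiar from linear waves \cite{DR,Va,Wa}. The energy bound in Section \ref{s:dom} combines passivity \cite{PW} with the Fourier argument of Fewster \cite{Fe}. Local flips of two copies of a theory appear in \cite{DL}, and thresholding of dyadic components in \cite{DJ}. For related inequalities between energy, relative entropy and the cost of preparing a state, see \cite{Lo,BA}.

\part{The Model}

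\section{The interacting quantum field theory}

\subsection{De Sitter space}
We set the radius equal to one and use conformal coordinates $x=(\tau,\psi)\in(-\frac\pi2,\frac\pi2)\times S^1$, with metric $(\dd\tau^2-\dd\psi^2)/\cos^2\tau$. A point is determined by the arc $A_x\doteq\{\alpha\mid|\alpha-\psi|<\frac\pi2-\tau\}$ at future infinity, on which $G\doteq SO_0(1,2)$ acts by M\"obius maps. Two points are space-like iff neither arc contains the other. The wedges are
\[
W(\alpha,\beta)\doteq\{x\mid\alpha\in A_x,\ \beta\notin\overline{A_x}\},\qquad W(\alpha,\beta)'=W(\beta,\alpha).
\]
Thus any two space-like points lie in opposite wedges. The boosts $a_t$ of $W_1\doteq W(0,\pi)$ move the end points of the arcs according to $\dot\alpha=-\sin\alpha$. The futures of $W_1$ and $W_1'$ are the expanding regions $\Gamma^+(W_1)=\{\pi\notin\overline{A_x}\}$ and $\Gamma^+(W_1')=\{0\notin\overline{A_x}\}$.

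\subsection{The model}
Throughout, $\sP$ is a real polynomial of degree $2n\ge4$, bounded from below. We take the following facts from \cite{BJM}.
\begin{itemize}
\item[$i.)$] The Hilbert space $\cH$ is the Fock space of canonical fields $\vp,\pi$ on $S^1$, that is, the $L^2$-space of the Gaussian measure $\mathbb P$ with covariance $(2\omega)^{-1}$. Here $\omega>0$ is an even Fourier multiplier, and $\omega-|D|$ is of order $-1$, where $D=-i\partial_\psi$.
\item[$ii.)$] The representation $U$ is generated by the free rotations and by boosts. The generator $L$ of $U(a_t)$ is the closure of $L_\circ+\int\cos\psi\,\wick{\sP(\vp)}$. The free generator $L_\circ$ is a second quantised operator and equals $\frac12\int\cos\psi\,\wick{\pi^2+\vp'^2+\mu^2\vp^2}$.
\item[$iii.)$] The invariant vacuum vector $\Omega$ is the normalised conditional expectation, given the field on the equator, of $\e^{-V(S_+)}$. Here $V(S_+)$ is the Euclidean interaction on a hemisphere, and $\e^{-V(S_+)}\in L^p$ for all $p<\infty$.
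\item[$iv.)$] The von Neumann algebra $\sA(W_1)$ of the time-zero fields in $W_1$ is a factor with commutant $\sA(W_1')$. The vector $\Omega$ is cyclic and separating for it, with modular operator $\e^{-2\pi L}$.
\end{itemize}
The model depends only on the interacting measure on the sphere. Changing the lower coefficients of $\sP$, we may therefore assume $\mu=1$.

Set $\rho_\Omega\doteq\langle\Omega,\cdot\,\Omega\rangle$, $\sigma_g\doteq{\rm Ad}\,U(g)$, $\sigma_t\doteq\sigma_{a_t}$ and $\sA(gW_1)\doteq\sigma_g(\sA(W_1))$. Following \cite{JM}, put $\sA(\mathcal O)\doteq\bigcap_{W\supset\mathcal O}\sA(W)$. The letter $\mathcal O$ always denotes a compact set contained in some wedge. By $iv.)$,
\begin{equation}\label{kms}
\|\e^{-\pi L}a\Omega\|\le\|a\|,\qquad\|1_{L<-y}\,a\Omega\|\le\e^{-\pi y}\|a\|,\qquad a\in\sA(W_1),
\end{equation}
and likewise for every other wedge.

\subsection{The main results}

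\begin{theorem}[Resonances]\label{A}
There are complex numbers $\Delta_j$ with $\Re\Delta_j>0$, finitely many in each half-plane $\Re\Delta\le M$, with the following property. Let $\mathcal O\subset\Gamma^+(W_1)$ and $\widetilde{\mathcal O}\subset\Gamma^+(W_1')$.
\begin{itemize}
\item[$i.)$] For every $M>0$, uniformly in $a\in\sA(\mathcal O)$ and $b\in\sA(\widetilde{\mathcal O})$, as $t\to\infty$,
\[
\rho_\Omega(b\,\sigma_t(a))=\rho_\Omega(b)\rho_\Omega(a)+\sum_{\Re\Delta_j\le M}\e^{-\Delta_jt}p_j(t;b,a)+O(\e^{-Mt})\|a\|\|b\|.
\]
The $p_j$ are polynomials in $t$ whose coefficients are bounded bilinear forms of finite rank.
\item[$ii.)$] For every normal state $\rho$, one has $\|(\rho\circ\sigma_t-\rho_\Omega)_{\upharpoonright\sA(\mathcal O)}\|\to0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Decomposition]\label{B}
There are finitely many (possibly zero) irreducible representations $u_1,\dots,u_d$ in the complementary or the principal series such that
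\[
U\cong 1\oplus u_1\oplus\dots\oplus u_d\oplus\bigoplus_{\mathbb N}L^2(G).
\]
\end{theorem}

\begin{remarks}\quad
\begin{itemize}
\item[$i.)$] By Theorem \ref{B}, matrix coefficients of $SO(2)$-finite vectors orthogonal to $\Omega$ decay at a common exponential rate, in all directions in $G$.
\item[$ii.)$] We do not compute the $\Delta_j$ or the $u_i$. In particular, we do not decide whether a principal series representation can occur discretely, as it does for a heavy free field.
\end{itemize}
\end{remarks}

\section{Energy forms}

\subsection{Lower bounds}
Let $\Num$ be the number operator and $\nabla\doteq\omega\vp+i\pi$ the functional derivative, so that $H_0\doteq\dd\Gamma(\omega)=\frac12\int\nabla^*\nabla$. Let $\vp_K$ be the field with Fourier modes $|k|\le K$, and $\sF$ the space of polynomials in finitely many modes. We write $\langle Y\rangle_\Psi$ for the value of a quadratic form. The logarithmic Sobolev inequality \cite{Gr} gives, for real functions $F$,
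\begin{equation}\label{lsi}
F\le2\Num+\log\mathbb E\,\e^F .
\end{equation}
We need Nelson's bound with the following dependence on the constants.

\begin{lemma}\label{nelson}
Let $F,F_K$ be Wick polynomials of degree at most $2n$, with $\|F-F_K\|_2\le aK^{-1/4}$ and $F_K\ge-a\log^nK$ for $K\ge2$. Then
\[
F\ge-\eta\Num-C_a\log^n(1/\eta),\qquad0<\eta\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Hypercontractivity gives
\begin{equation}\label{tail}
\mathbb P(|F-F_K|>K^{-1/8})\le C\exp(-cK^{1/(8n)}).
\end{equation}
Summing over dyadic $K$, we find $\log\mathbb E\,\e^{-2F/\eta}\le C\eta^{-1}\log^n(1/\eta)$. Now use \eqref{lsi}.
\end{proof}

We always obtain $F_K$ by replacing $\vp$ by $\vp_K$. The first hypothesis holds for $\int w\,\wick{\prod_im_i(D)\vp}$, with $w$ smooth and $m_i$ bounded. By Young's inequality, the second one holds for $\sum_j\int w_j\wick{\vp^j}$ if
\begin{equation}\label{young}
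w_{2n}\ge0,\qquad|w_j|\le Cw_{2n}^{j/2n}.
\end{equation}

\subsection{The stress-energy tensor}
On the circle at conformal time $\tau$, the potential is
\[
P(x)=P_\tau(x)\doteq\frac1{\cos^2\tau}\exp\Bigl(-\frac{\log\cos\tau}{4\pi}\,\partial_x^2\Bigr)\bigl(\sP(x)+\tfrac12x^2\bigr).
\]
Let $\lambda>0$ be its leading coefficient, and let $e_\pm\doteq\frac14\wick{(\pi\pm\vp')^2}$. A pair $f=(f_+,f_-)$ of smooth real functions describes a vector field with \emph{lapse} $N_f$ and \emph{shift} $S_f$, where $f_\pm=N_f\pm S_f$. Define
\begin{gather*}
\Kin(w)\doteq\int w(e_++e_-),\qquad\Pot(w)\doteq\int w\,\wick{P(\vp)},\qquad h(w)\doteq\Kin(w)+\Pot(w),\\
T(f)\doteq\int(f_+e_++f_-e_-)+\Pot(N_f),\qquad H\doteq h(1)+{\rm const}\ge1 .
\end{gather*}
The kinetic part of $T(f)$ is the second quantisation of a first order operator, plus pair terms with a Hilbert--Schmidt kernel. It is therefore $H_0$-bounded.

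The operator $H$ is $H_0$ plus a function to which Lemma \ref{nelson} applies. By \cite{SHK}, it is essentially self-adjoint, and ${\rm Ran}\,\e^{-H}\subset\mathscr D(H_0)\cap L^p$ for some $p>2$. The space $\sF$ is dense in $\mathscr D(H_0)\cap L^p$: apply $\e^{-sH_0}$, condition on finitely many modes, and approximate by polynomials. Thus $\sF$ is a core. By Lemma \ref{nelson}, the form domain $Q$ of $H$ does not depend on $\tau$, and $H\ge cH_0-C$. Counting partitions, we get
\begin{equation}\label{count}
{\rm rank}\,1_{H\le E}\le\e^{C\sqrt E}.
\end{equation}
A form $Y$ is \emph{negligible} if $\pm Y\le\eta H+C_\eta$ for all $\eta>0$. Potentials of degree less than $2n$ are negligible.

\begin{lemma}\label{quad}\quad
\begin{itemize}
\item[$i.)$] {\rm(Cf.\ Flanagan \cite{Fl}.)} If $w\ge0$ is smooth, then $\int we_\pm$ is bounded from below.
\item[$ii.)$] Let $q_\Lambda=\sum k_1a^*a+(\sum k_2a^*a^*+{\rm h.c.})$, with $k_1,k_2$ bounded in operator norm uniformly in $\Lambda$, and $\|\omega^{-1/2}k_2\|_{HS}=O(\log\Lambda)$. Suppose that the part of $q_\Lambda$ quadratic in $\pi$ has coefficients tending to zero. Then $\pm q_\Lambda\le o(1)(H+\Lambda)$ as $\Lambda\to\infty$.
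\end{itemize}
\end{lemma}

\begin{proof}
$i.)$ Put $j_l\doteq\int\sqrt w\,\e^{\pm il\psi}(\pi\pm\vp')$, with the sign in the exponent chosen so that $j_l$ is mainly an annihilator for $l>0$. By Parseval, $\int we_\pm$ is a positive multiple of $\wick{j_0^2}+2\sum_{l>0}\wick{j_l^*j_l}$. Since $\sqrt w$ is Lipschitz and $\omega-|D|$ is of order $-1$, we have $\sum_{l\ge0}\|j_l1\|^2<\infty$.

$ii.)$ The commutation relations and the Schwarz inequality give, for unit vectors,
\[
|\langle q_\Lambda\rangle|\le C\max_i\|\omega^{-1/2}k_i\omega^{-1/2}\|\,\langle H_0\rangle+2\|\omega^{-1/2}k_2\|_{HS}\langle H_0\rangle^{1/2}.
\]
Thus the terms containing a mode above $K$ are bounded by $CK^{-1/2}H_0+o(\Lambda)$. For the finitely many remaining terms, use that $\|\pi_K\|_2^2\le C_KH$ and that $\|\vp_K\|_2^2$ is negligible.
\end{proof}

In particular, $\wick{\langle\vp,B\vp\rangle}$ is negligible for bounded $B$. Since $\omega w\omega-DwD$ is bounded,
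\begin{equation}\label{grad}
\textstyle\int w\,\nabla^*\nabla-2\Kin(w)\quad\text{is negligible.}
\end{equation}

\begin{lemma}
As forms on $\sF$, and up to an additive constant,
\begin{align}\label{comm}
i[T(k),T(f)]={}&\sum_\pm\pm\int(f_\pm k_\pm'-f_\pm'k_\pm)e_\pm+\Pot\bigl((N_kS_f-N_fS_k)'\bigr)\\
&+\frac1{4\pi}\int(N_kS_f'-N_fS_k')\,\wick{P''(\vp)}.\nonumber
\end{align}
\end{lemma}

\begin{proof}
With $N=N_k$ and $S=S_k$, the operator $T(k)$ generates
\begin{equation}\label{eom}
\dot\vp=N\pi+S\vp',\qquad\dot\pi=(N\vp'+S\pi)'-N\wick{P'(\vp)}.
\end{equation}
The first line of \eqref{comm} is the resulting Poisson bracket. Double contractions between kinetic terms give a constant. Those between a kinetic and a potential term give the variation of the Wick constant. The covariance is $-\frac1{2\pi}\log|\psi-\psi'|$ plus a $C^1$ function, so this variation is $-S'/2\pi$. This accounts for the second line.
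\end{proof}

Call a symmetric operator $A$ on $\sF$ \emph{admissible} if $\|A\Psi\|\le C_p(\|H_0\Psi\|+\|\Psi\|_p)$ for all $p>2$, and if $A$ and $i[H,A]$ are form bounded by $H$. These bounds extend to ${\rm Ran}\,\e^{-H}$. By the commutator theorem (\cite[Theorem X.36]{RS}, \cite{Fr}), such an $A$ is $H$-bounded and essentially self-adjoint on $\sF$, and $\e^{itA}$ is a strongly continuous group on $Q$ with norm at most $\e^{C|t|}$. Every $T(k)$ is admissible.

Let $A$ be admissible, with $i[T(k),A]$ form bounded by $H$. If $\Phi_t$ and $\Xi_t\doteq(\partial_t+iT(k))\Phi_t$ are continuous in $Q$, then
\begin{equation}\label{heis}
\partial_t\langle A\rangle_{\Phi_t}=\langle i[T(k),A]\rangle_{\Phi_t}+2\Re\langle\Xi_t,A\Phi_t\rangle .
\end{equation}
Indeed, this holds for $(1+\epsilon H)^{-1}\Phi_t$, and $[T(k),(1+\epsilon H)^{-1}]\to0$ strongly on $Q$.

\begin{lemma}\label{vac}
The vector $\Omega$ lies in $Q$ and in $\mathscr D(\Num^m)$ for all $m$.
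\end{lemma}

\begin{proof}
The functional derivatives of $\e^{-V(S_+)}$ are polynomials times $\e^{-V(S_+)}$, and hence are square integrable. Conditioning commutes with the number operator, so $\Omega\in\mathscr D(\Num^m)$.

Up to a constant, $\nabla(\psi)\Omega$ is the conditional expectation of $\e^{-V(S_+)}\int_{S_+}p(y,\psi)\wick{\sP'(\Phi(y))}\,\dd y$. Here $\Phi$ is the Euclidean field and $p\le C/{\rm dist}(y,\psi)$ is the Poisson kernel. Since $p(\cdot,\psi)$ is bounded in $L^{3/2}(S_+)$, the integral is bounded in $L^4$. Hence $\Omega\in\mathscr D(H_0^{1/2})\cap L^4\subset Q$.
\end{proof}

\subsection{A Cauchy surface beyond the horizon}
The forms $H=H_\tau$ depend smoothly on $\tau$ and have a common domain. They therefore generate a unitary propagator $\mathcal U(\tau)$, which is strongly continuous on $Q$ and solves the Schr\"odinger equation in $Q^*$ \cite{Ki}. The proof of \eqref{heis} applies to it as well.

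The Killing fields are spanned by $k_\pm=\pm1$ and $k_\pm=\cos(\psi-\alpha\pm\tau)$. From $\partial_\tau P=\tan\tau\,(2P+P''/4\pi)$ and \eqref{comm} one finds $\partial_\tau T(k)+i[H,T(k)]=0$; the additive constant vanishes by rotation invariance. So $\mathcal U(\tau)$ transforms the generators of $U$ into the operators $T(k)$ at time $\tau$.

\emph{We now transport the theory to the circle $\Sigma\doteq\{\tau=\frac\pi3\}$}, keeping the notation. Thus $\Omega\in Q$, and $L=T(k)$ with $k_\pm=\cos(\psi\pm\frac\pi3)$. The wedge $W_1$ meets $\Sigma$ in $|\psi|<\frac\pi6$. For an open interval $I\subset\Sigma$, let $\cR(I)$ be generated by the Weyl operators supported in $I$. These algebras are additive, and $\cR(I)'=\cR(\Sigma\setminus\overline I)$ \cite{Ar}.

\begin{proposition}\label{loc}
If $I\subset W$, then $\cR(I)\subset\sA(W)$.
\end{proposition}

\begin{proof}
The field evolved with $\mathcal U$ is a distribution on de Sitter space with values in the forms on $Q$. By \eqref{eom} and \eqref{heis} it is $G$-covariant, and $\partial_\tau\vp=\pi$. When smeared inside $W_1$, it is therefore an integral of boosted time-zero fields affiliated with $\sA(W_1)$. So it commutes on $Q$ with the smooth Weyl operators generating $\sA(W_1')$, which preserve $Q$.

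Conjugate with $U(g)$, where $W=gW_1$, and pass to sharp time. The fields $\vp(f)+\pi(f')$ supported in $I$ then commute, on their core $Q$, with unitary generators of $\sA(W)'$ which preserve $Q$.
\end{proof}

By separating points with wedges and using compactness, additivity and duality, we obtain two further inclusions. First, $\sigma_g(\cR(I))\subset\cR(I')$ if $g\overline I$ is space-like to $\Sigma\setminus I'$. Second, $\sA(\mathcal O)\subset\cR(I)$ if $\mathcal O$ is a small neighbourhood of a point of $I$. Put
\[
J\doteq(-\tfrac\pi2,\tfrac\pi2),\qquad J_*\doteq(-\tfrac\pi4,\tfrac\pi4),\qquad\cM\doteq\cR(J).
\]
The flow $\dot\alpha=-\sin\alpha$ contracts the arcs towards $0$. Hence
\begin{equation}\label{contract}
\sigma_t(\cM)\subset\cM\quad(t\ge0),\qquad\sigma_t(\cM)\subset\cR(J_*)\quad(t\text{ large}).
\end{equation}

\part{High Energies}

\section{The macroscopic limit}

We allow one or two copies of the field, indicated by subscripts; for two copies, $H=H_1+H_2$. We also allow a tensor factor $\mathcal K$ on which the fields do not act. An \emph{energy form} is
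\[
Y=Y_0+\int\wick{q(\psi,\vp)},\qquad Y_0=\sum_i\int(f_{i,+}e_{i,+}+f_{i,-}e_{i,-}),
\]
where $q$ is a polynomial of degree at most $2n$, and all coefficients are smooth. Let $q^{\rm top}$ be the part of degree $2n$. We call $Y$ \emph{elliptic} if $Y\ge cH-C$; it then defines a self-adjoint operator with form domain $Q$.

Fix a sequence $\Lambda\to\infty$ and a free ultrafilter. In the Hilbert space ultraproduct, let $\bH$ be the closure of the bounded sequences $\Psi=(\Psi_\Lambda)$ with $\langle H\rangle_{\Psi_\Lambda}=O(\Lambda)$. The group $U$ preserves $\bH$. We say that $\mathbf Y\le z$ \emph{on} $\Psi$ if $1_{\mathbf Y>z}\Psi=0$.

\begin{proposition}\label{macro}
To the energy forms $Y$ correspond strongly commuting self-adjoint operators $\mathbf Y$ on $\bH$, with $|\mathbf Y|\le C\mathbf H$, such that
\begin{itemize}
\item[$i.)$] $\mathbf Y$ depends linearly on $(f,q^{\rm top})$, and is positive if $f_{i,\pm}\ge0$ and $q^{\rm top}\ge0$;
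\item[$ii.)$] if $Y$ is elliptic or a generator of $U$, then $F(Y/\Lambda)$ induces $F(\mathbf Y)$ for all bounded continuous $F$;
\item[$iii.)$] if $X$ is elliptic and $R=(1+X/\Lambda)^{-1}$, then $R(Y/\Lambda)R$ induces $\mathbf Y(1+\mathbf X)^{-2}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Kinetic terms.} Define $\bH_0\supset\bH$ using $H_0$ in place of $H$, and let $\mathbf H_0$ be induced by $H_0/\Lambda$. Truncate the Fourier series of $f$ and the pair kernel. Up to an arbitrarily small error relative to $H_0+1$, the operator $Y_0$ then changes $H_0$ by a bounded amount. So $Y_0/\Lambda$ induces an operator $\mathbf Y_0$ on $\bH_0$, which commutes with $\mathbf H_0$ and is bounded by it. These operators commute with each other, because $[Y_0,Y_0']$ is $H_0$-bounded by \eqref{comm}.

\emph{Potential terms.} Put $\kappa\doteq\Lambda\log\Lambda$, $\Gamma\doteq\int|\vp_\kappa|^{2n}$ and $\Gamma_q\doteq\int q^{\rm top}(\psi,\vp_\kappa)$. On the set $\Gamma\le M\Lambda$, Bernstein's inequality gives
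\begin{equation}\label{bern}
\int|\vp_\kappa|^{4n-2}\le C\,\Gamma(\kappa\Gamma)^{1-1/n}\le C_M\Lambda^{3-2/n}\log\Lambda .
\end{equation}
Let $F$ be $\chi(\Gamma/\Lambda)$ or $\chi(\Gamma/\Lambda)\Gamma_q/\Lambda$, with $\chi\in C_c^\infty(\mathbb R)$. By \eqref{bern}, the gradient of $F$ in $L^2(S^1)$ is uniformly $o(\Lambda^{1/2})$. We can write $Y_0=\nabla^*y\nabla+(\nabla k\nabla+{\rm h.c.})$, with $y$ bounded and $k\omega^{1/2}$ Hilbert--Schmidt. The Leibniz rule then yields
\begin{equation}\label{slow}
\|(H_0+\Lambda)^{-1/2}[Y_0,F](H_0+\Lambda)^{-1/2}\|\to0,
\end{equation}
and the same for $H_0$. So the functions $F$ act on $\bH_0$ and commute with $\mathbf H_0$ and all $\mathbf Y_0$.

Lemma \ref{nelson} and the $L^{2n}$-boundedness of Fourier truncation give $\Gamma\le C(H+\log^n\kappa)$. Hence every vector of $\bH$ is a limit of \emph{regular} vectors
\[
\Phi=\chi(\Gamma/\Lambda)\Psi,\qquad\Psi=1_{H_0\le M\Lambda}\Psi .
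\]
For large $\Lambda$, these do not depend on the modes above $\kappa$. Expand $\int\wick q$ in Wick powers of those modes. Their covariance $C_\kappa$ has operator norm $O(1/\kappa)$, and $\int|C_\kappa|^j=O(1/\kappa)$ for $j\ge2$ by Hausdorff--Young. With \eqref{bern}, the terms containing high modes contribute $O(\Lambda^{2-2/n}\log^C\Lambda)$ to the squared norm. Therefore
\begin{equation}\label{pot}
\textstyle\|(\int\wick q-\Gamma_q)\Phi\|=o(\Lambda).
\end{equation}
In particular, regular vectors lie in $\bH$. On $\bH$, let $\boldsymbol\Gamma_q$ be induced by $\Gamma_q/\Lambda$, and put $\mathbf Y\doteq\mathbf Y_0+\boldsymbol\Gamma_q$. The regular vectors span a core. Lemma \ref{quad} gives $i.)$, and hence $|\mathbf Y|\le C\mathbf H$.

\emph{Functional calculus.} By \eqref{slow} and \eqref{pot}, for regular $\Phi$ the sequence $Y\Phi/\Lambda$ differs from a representative of $\mathbf Y\Phi$ by $o(1)$ in the norm $\|(1+H/\Lambda)^{-1/2}\cdot\|$. For $Y$ as in $ii.)$, the resolvents $(Y/\Lambda\pm i)^{-1}$ are uniformly bounded for both norms $\|(1+H/\Lambda)^{\pm1/2}\cdot\|$. So they preserve $\bH$ and map $(\mathbf Y\pm i)\Phi$ to $\Phi$. This proves $ii.)$. Finally, $R(Y/\Lambda)R$ is the derivative at $\epsilon=0$ of $-(1+(X+\epsilon Y)/\Lambda)^{-1}$, uniformly in $\Lambda$. This proves $iii.)$.
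\end{proof}

\section{The red shift}

\subsection{A virial inequality}
Classically, the virial identity bounds the time average of $n\Pot$ by that of $\Kin$. The virial $\int\vp\pi$ is too singular in the quantum theory. We therefore keep only those parts of the field which exceed the vacuum fluctuations. Let $N$ and $S$ be the lapse and the shift of $L$.

\begin{proposition}\label{virial}
Let $w=N\tilde w\ge0$, with $\tilde w$ smooth, and let $\eta>0$. There are admissible operators $A_m$, $m\in\mathbb N$, such that $\pm A_m\le\eta H+C_\eta$ and $\pm i[L,A_m]\le C_\eta H$. Moreover, on each vector of $Q$,
\[
\limsup_{m\to\infty}\,i[L,A_m]\le2\Kin(w)-2n\Pot(w)+\eta H+C_\eta .
\]
\end{proposition}

\begin{proof}
Let $K_j=2^jK_0$, with $K_0$ large, and $r_j=\log K_j$. Choose a smooth dyadic partition $\sum_{j\ge0}D_j^2=1$ by real even multipliers, with $D_0$ supported in $|k|\le2K_0$ and $D_j$ in $K_j/2\le|k|\le2K_j$. Put $\vp_j=D_j\vp$ and $\pi_j=D_j\pi$.

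Let $\gamma$ be smooth, even and non-decreasing on $\mathbb R^+$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\gamma_j=\gamma(\vp_j/r_j)$ and $g_j=\int_0^{\vp_j}\gamma(x/r_j)^2\,\dd x$, and let $1_j(\psi)$ be the indicator of $|\vp_j(\psi)|>r_j$. Then $|g_j|\le|\vp_j|\gamma_j^2$ and $|g_j-\vp_j|\le2r_j$. Define
\[
A_m\doteq\tfrac12\sum_{j\le m}\int\tilde w\,(g_j\pi_j+\pi_jg_j).
\]
In this proof a term is called \emph{small} if it lies between $\pm(\epsilon(K_0)H+C(K_0))$, uniformly in $m$, with $\epsilon(K_0)\to0$. We proceed in four steps.

$i.)$ \emph{Vacuum fluctuations.} For $j\ge1$, the Gaussian variable $\vp_j(\psi)$ has variance comparable to one. Let $\Num_{j,\psi}$ be the number operator of this single mode. By \eqref{lsi}, $c\,r_j^2\,1_j(\psi)\le2\Num_{j,\psi}+C\e^{-cr_j^2}$. Since $\sum K_j^2\int\Num_{j,\psi}\,\dd\psi\le CH_0$, it follows that
\begin{equation}\label{active}
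\textstyle\sum_{j\ge0}K_j^2\int1_j\quad\text{is small.}
\end{equation}
Let $b_j=B_j\nabla+{\rm h.c.}$, where $B_j$ is bounded on $L^2(S^1)$ and involves only frequencies $O(K_j)$. At a fixed point $\psi$, the commutator of $B_j\nabla$ with its adjoint is $O(K_j^2)$, and that with $\gamma_j$ is $O(K_j1_j)$. Therefore
\begin{equation}\label{linear}
\|\gamma_jb_j(\psi)\Psi\|\le2\|(B_j\nabla)(\psi)\Psi\|+CK_j\|1_j(\psi)\Psi\|.
\end{equation}

$ii.)$ \emph{A random cut-off.} Let $E_j$ be the event $\|\vp_j\|_\infty>r_j$. Let $j_*$ be the largest $j\ge1$ for which it occurs, and $j_*=0$ if there is none. Splitting off the vacuum of the modes in the $j$-th block gives $1_{E_j}\le2\Num_j+2\mathbb P(E_j)$, with $\Num_j$ the number operator of that block. Also $\mathbb P(E_j)\le CK_j\e^{-cr_j^2}$. Hence $K_{j_*}\le CH_0+C(K_0)$.

Let $K_*$ be the least dyadic $K\ge K_{j_*}^8$ such that
\[
\|\wick{\vp^l}-\wick{\vp_K^l}\|_{H^{-1}(S^1)}\le K^{-1/8},\qquad l\le2n .
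\]
By the bound on $K_{j_*}$, the Hilbert space valued version of \eqref{tail}, and \eqref{lsi}, every power of $\log K_*$ is negligible. Put $\Gamma_*=\int\vp_{K_*}^{2n}$. Then, pointwise,
\begin{equation}\label{path}
\Pot(w)=\lambda\int w\vp_{K_*}^{2n}+O\bigl((1+\Gamma_*)^{1-1/2n}\log^nK_*\bigr).
\end{equation}
Taking $w=1$, we see that $\Gamma_*\le CH+C(K_0)$. So the error in \eqref{path} is small, even with a higher power of the logarithm. So is $\sum_j\int\vp_j^21_j\le\|\vp_{K_*}\|_2^2$.

Together with \eqref{active} and \eqref{linear}, this shows that $\sum_j\int g_jb_j$, symmetrically ordered, is small whenever $\sum B_j^*B_j\le C$. In particular, $A_m$ is small.

$iii.)$ \emph{The kinetic part of $L$.} Its commutator with $A_m$ is the Weyl ordered Poisson bracket. By \eqref{eom} and partial integration, this is
\[
\sum_{j\le m}\int\Bigl\{w\gamma_j^2(\pi_j^2-\vp_j'^2)-\tilde w'g_j(S\pi_j+N\vp_j')+\tilde w\gamma_j^2\pi_jb_j+\tilde wg_j\tilde b_j\Bigr\},
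\]
where $b_j=[D_j,N]\pi+[D_j,S]\vp'$ and $\tilde b_j=([D_j,N]\vp'+[D_j,S]\pi)'$. The commutators with $D_j$ have norm $O(K_j^{-1})$ and are localised in frequency, since $N$ and $S$ are trigonometric polynomials.

The terms containing $g_j$ are small by $ii.)$. In the other terms we may order each product $\gamma_j^2bb'$ as $\Re\,(\gamma_jb)^*(\gamma_jb')$. The difference is $O(K_j^21_j)$, which is small by \eqref{active}. By \eqref{linear}, the term containing $b_j$ is then small. The term containing $\vp_j'^2$ is negative and bounded by a multiple of $H$. For $\pi_j$ we have $B_j=D_j/2i$, and $\sum_{j\le m}D_jwD_j\le w+CK_0^{-1}$. So the remaining term is at most $\int w\nabla^*\nabla$ plus a small term. By \eqref{grad}, the total is at most $2\Kin(w)$ plus a small term.

$iv.)$ \emph{The potential part of $L$.} It contributes $-\int N\xi_m\wick{P'(\vp)}$, where $\xi_m=\sum_{j\le m}D_j(\tilde wg_j)$. Only $j\le j_*$ occur in this sum, so $\|\xi_m\|_{H^1}\le CK_*^{1/8}\|\xi_m\|_2$. We may thus replace $\wick{P'(\vp)}$ by $\wick{P'(\vp_{K_*})}$, with an error $O(\|\xi_m\|_2)$.

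Now use $|g_j-\vp_j|\le2r_j$ for $j\le j_*$, and $|\vp_j|\le r_j$ for $j>j_*$. This gives $\|\xi_m\|_{2n}\le C(\Gamma_*^{1/2n}+\log^2K_*)$ for all $m$, and
\[
\|\xi_m-\tilde w\vp_{K_*}\|_{2n}\le CK_0^{-1}\Gamma_*^{1/2n}+C\log^2K_*,\qquad m\ge j_* .
\]
Hence the contribution is dominated by $C(\Gamma_*+\log^CK_*)$. By \eqref{path}, it converges pointwise to $-2n\Pot(w)$ plus a small term. Dominated convergence gives the assertion.

The same estimates with $N=1$ and $S=0$ show that $A_m$ is admissible.
\end{proof}

\subsection{Decay of the local energy}
Fix an even $\chi\in C_c^\infty(J)$, non-increasing in $|\psi|$ and equal to $1$ on $[-\frac\pi3,\frac\pi3]$. Put $Z\doteq h(\chi\cos\psi)$.

\begin{theorem}\label{red}
Let $\Psi\in\bH$ and $t\ge0$. If $\mathbf Z\le z$ on $\Psi$, then $\mathbf Z\le\e^{-t/4}z$ on $\e^{-itL}\Psi$.
\end{theorem}

\begin{proof}
Form inequalities in this proof hold modulo negligible terms. With $\tau=\frac\pi3$, formula \eqref{comm} gives
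\begin{align*}
i[L,Z]={}&\sin\tau\,\bigl(\Pot(\chi\cos2\psi)-\Kin(\chi)\bigr)\\
&+\int\chi'\cos\psi\,\bigl\{-\cos(\psi+\tau)e_++\cos(\psi-\tau)e_-+\sin\tau\sin\psi\,\wick{P(\vp)}\bigr\}.
\end{align*}
The three weights in the second line are non-positive, because $\supp\chi'$ lies beyond the horizon. Write $\Pot-\Kin=-\frac13h+\frac23(2\Pot-\Kin)$. Since $n\ge2$ and $\frac13\sin\tau>\frac14$, we obtain
\[
i[L,Z]\le-\tfrac14Z+\tfrac1{\sqrt3}\bigl(n\Pot(\chi)-\Kin(\chi)\bigr).
\]
Choose $C_0$ with $i[L,H]\le C_0H$. For $\beta>0$, the form $X_s\doteq\e^{s/4}Z+\beta\e^{-C_0s}H$ is elliptic, and
\[
\dot X_s\doteq\partial_sX_s+i[L,X_s]\le\tfrac1{\sqrt3}\e^{s/4}\bigl(n\Pot(\chi)-\Kin(\chi)\bigr).
\]

Let $R_s=(1+X_s/\Lambda)^{-1}$ and $\Psi_s=\e^{-isL}\Psi$. By \eqref{heis}, the Heisenberg derivative of $R_s$ is $-R_s(\dot X_s/\Lambda)R_s$. Fix $p\in\mathbb N$ and put $\Phi_s=R_s(1-R_s)^p\Psi_s$. By Proposition \ref{macro} $iii.)$,
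\begin{equation}\label{moment}
\partial_s\langle(1-R_s)^{2p+1}\rangle_{\Psi_s}=(2p+1)\Lambda^{-1}\langle\dot X_s\rangle_{\Phi_s}+o(1).
\end{equation}
This is uniform for $s\in[0,t]$, as one sees by letting $s$ depend on $\Lambda$.

Both $\Phi_s$ and $(\partial_s+iL)\Phi_s$ are bounded and have energy $O(\Lambda)$. Take the operators $A_m$ of Proposition \ref{virial} for $w=\chi$; note that $N>0$ on $J$. By \eqref{heis},
\[
\int_0^t\e^{s/4}\langle i[L,A_m]\rangle_{\Phi_s}\dd s=O(\eta\Lambda+C_\eta),
\]
uniformly in $m$. Let $m\to\infty$ and use Fatou's lemma. Since $\eta$ is arbitrary, the integral of \eqref{moment} over $[0,t]$ is at most $o(1)$.

Thus the odd moments of $\mathbf X_t/(1+\mathbf X_t)$ in $\Psi_t$ do not exceed those of $\mathbf X_0/(1+\mathbf X_0)$ in $\Psi$. Suppose first that $\mathbf H\le M$ on $\Psi$. Letting $p\to\infty$, we find $\e^{t/4}\mathbf Z\le\mathbf X_t\le z+\beta M$ on $\Psi_t$. Now let $\beta\to0$. For general $\Psi$, apply this to $1_{\mathbf H\le M}\Psi$ and let $M\to\infty$.
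\end{proof}

\section{Local exchange of two fields}

Let $0\le\theta\le\frac\pi2$ be smooth, $\cs=\cos\theta$ and $\sn=\sin\theta$. By Shale's theorem, the map $\vp_1+i\vp_2\mapsto\e^{i\theta}(\vp_1+i\vp_2)$ preserves the Gaussian measure class. Let $B_\theta$ be the associated unitary, so that $B_\theta^*\vp_2B_\theta=\sn\vp_1+\cs\vp_2$ and $B_\theta B_{\tilde\theta}=B_{\theta+\tilde\theta}$. Where $\theta=\frac\pi2$, it transfers the state of the first field to the second one.

The mean energy created by $B_\theta$ diverges logarithmically. To remove the divergence, let $\mathsf z$ be the convolution with $\frac12{\rm sign}(\psi)\zeta(\psi/\eta^2)$. Here $\zeta\in C_c^\infty(-1,1)$ is even and equals $1$ near $0$, and $\eta$ is small. Put
\[
\mathsf k\doteq-\tfrac12\theta'\mathsf z,\qquad\mathsf t\doteq\e^{i\theta}(1+i\mathsf k).
\]
Let $B_{\theta,\eta}$ implement $\vp_1+i\vp_2\mapsto\mathsf t(\vp_1+i\vp_2)$; the momenta transform with $(\mathsf t^*)^{-1}$. Let $\iota\Psi\doteq\Psi\otimes1$ add a second field in the Fock vacuum.

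\begin{lemma}\label{split}\quad
\begin{itemize}
\item[$i.)$] The unitary $B_{\theta,\eta}$ preserves $Q$. If $I\supset\supp\theta$ and $\eta$ is small, then $B_\theta$ and $B_{\theta,\eta}$ lie in $\cR(I)\otimes\cR(I)$. They act in the same way on fields at distance more than $\eta^2$ from $\supp\theta'$.
\item[$ii.)$] Let $u=B_{\theta,\eta}\iota$, and let $f=\tilde f$ near $\supp\theta$. Up to errors between $\pm C(\eta H+\log^n\frac1\eta)$,
\begin{align*}
u^*\bigl(T_1(f)+T_2(\tilde f)\bigr)u&=T(f)+\int N_f\,\wick{P(\cs\vp)+P(\sn\vp)-P(\vp)+\tfrac12\theta'^2\vp^2},\\
u^*H_2u&=\Kin(\sn^2)+\int\wick{P(\sn\vp)-\tfrac12\sn\sn''\vp^2}.
\end{align*}
\item[$iii.)$] $B_\theta$ induces a unitary on $\bH$. Let $Y$ be an energy form whose kinetic weights for the two fields agree near the closure of $\{0<\theta<\frac\pi2\}$. Define $Y^\theta$ by exchanging these weights on $\{\theta=\frac\pi2\}$ and rotating the argument of the potential by $\theta$. Then $B_\theta^*\mathbf YB_\theta=\mathbf Y^\theta$.
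\end{itemize}
\end{lemma}

\begin{proof}
We have $\partial\mathsf z=1-\mathsf m$, with $\mathsf m$ a mollifier at scale $\eta^2$, and $\|\mathsf z\|_{L^p\to L^p}\le C\eta^2$. The symbol of $\mathsf z$ satisfies
\begin{equation}\label{symbol}
|\hat{\mathsf z}(k)|+|k\hat{\mathsf z}'(k)|\le C\min(\eta^2,|k|^{-1}).
\end{equation}
The right hand side has $\ell^2$-norm $O(\eta)$. All kernels below decay rapidly away from $|k|=|l|$, uniformly in $\eta$.

$i.)$ Modulo operators of order $-1$, uniformly in $\eta$, we have $\e^{-i\theta}\omega\e^{i\theta}=\omega+\theta'{\rm sign}(D)$, and hence $\mathsf t^*\omega\mathsf t-\omega=\theta'{\rm sign}(D)\mathsf m$. The pair coefficient of the Bogoliubov transformation is
\[
\beta=\tfrac12\omega^{-1/2}(\mathsf t^*)^{-1}(\mathsf t^*\omega\mathsf t-\omega)\omega^{-1/2},
\]
so $\|\omega^{1/2}\beta\|_{HS}^2\le C\log\frac1\eta$. Thus $B_{\theta,\eta}$ exists, and it and its inverse have norm $O(\log^{1/2}\frac1\eta)$ on $\mathscr D(H_0^{1/2})$.

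The rotation $\e^{i\theta}$ does not change the Wick constants, and $\mathsf k$ changes them by $O(\eta)$. By Lemma \ref{nelson}, the transform of a potential therefore differs from the rotated potential by at most $C\eta(\Pot_1(1)+\Pot_2(1)+\Num+C)$. So $Q$ is preserved. The localisation follows from duality.

$ii.)$ Substitute the transformed fields inside the Wick dots, and set $\vp_2=\pi_2=0$. Reordering the kinetic terms produces a constant $O(\log\frac1\eta)$, by $i.)$. The terms without $\mathsf k$ are those displayed, after a partial integration. The potential terms with $\mathsf k$ were estimated above.

Among the kinetic terms with $\mathsf k$, the only ones of order zero have the form $\langle\pi,w\mathsf z\tilde w\pi\rangle$ or $\langle\vp',w\mathsf z\tilde w\vp'\rangle$. Since $\mathsf z$ is antisymmetric, only commutators of $\mathsf z$ with smooth functions contribute to them. Hence all kinetic terms with $\mathsf k$ have kernels controlled by \eqref{symbol}. Their Hilbert--Schmidt norm is $O(\eta)$, so they are bounded by $C\eta(\Num+1)$.

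$iii.)$ The unitary $B_\theta^*B_{\theta,\eta}$ is the exponential of a quadratic operator whose kernels have Hilbert--Schmidt norm $O(\eta)$. So $\|(B_{\theta,\eta}-B_\theta)(\Num+1)^{-1}\|\le C\eta$. For $\eta=\Lambda^{-10}$, the two unitaries therefore induce the same map on $\bH$, and this map preserves $\bH$.

The kinetic part of $B_{\theta,\eta}^*YB_{\theta,\eta}-Y^\theta$ has bounded kernels, since the first order terms cancel. Its part quadratic in $\pi$ is $O(\eta^2)$. Apply it to the Fock vacuum and use the bounds in $i.)$; this gives $\|\omega^{-1/2}k_2\|_{HS}=O(\log\Lambda)$, and a constant term of the same order. By Lemma \ref{quad}, the whole difference is $o(1)(H+\Lambda)$. For elliptic $Y$, comparison of the resolvents gives the claim; the case $Y=H$ also gives surjectivity on $\bH$. The general case follows by linearity.
\end{proof}

\part{Return to Equilibrium}

\section{The energy of dominated states}\label{s:dom}

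A vector $\Psi\in\cH\otimes\mathcal K$ with $\|\Psi\|\le1$ is \emph{$\Lambda$-dominated on $I$} if $\|a\Psi\|^2\le\e^\Lambda\|a\Omega\|^2$ for all $a\in\cR(I)$. We always assume that $\Lambda$ is large.

In the local arguments of this section, $\supp\theta$ is a short interval inside $I$ and inside a wedge. We denote the boost generator of this wedge again by $L=T(k)$, and the boosts by $\sigma_t$. Then $k_\pm>0$ on $\supp\theta$. Fix an elliptic $X=T(\tilde k)$ with $\tilde k=k$ near $\supp\theta$. Fix also $t_0>0$ such that $\sigma_t$ maps the algebra of a neighbourhood of $\supp\theta$ into $\cR(I)$ for $|t|\le t_0$.

\subsection{The mean energy}

\begin{lemma}\label{passive}
If $\Psi$ has finite energy and is $\Lambda$-dominated on $I$, then, for small $\eta$,
\[
\int_{|t|<t_0/4}\langle h(\sn^2)\rangle_{\e^{-itL}\Psi}\,\dd t\le C\bigl(\Lambda+\eta\langle H\rangle_\Psi+\log^n\tfrac1\eta\bigr).
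\]
\end{lemma}

\begin{proof}
Let $u=B_{\theta,\eta}\iota$. Choose $\epsilon>0$ and a constant such that $X'=X-\epsilon H+{\rm const}$ is elliptic and positive. We claim that, for some $c>0$,
\begin{equation}\label{lower}
u^*(L_1+X_2')u-L\le-c\,h(\sn^2)+C\bigl(\eta H+\log^n\tfrac1\eta\bigr).
\end{equation}
Indeed, by Lemma \ref{split} the kinetic term on the left is $-\epsilon\Kin(\sn^2)$. The coefficient of $\vp^{2n}$ is
\[
-\lambda\bigl(N_k(1-\cs^{2n}-\sn^{2n})+\epsilon\sn^{2n}\bigr)\le-c'\sn^2 .
\]
The coefficient of $\vp^j$ is $O(\sn^2)$ for $j\ge3$. It is $O(\sn)$ for $j=1,2$, because $\theta'^2\le C\theta$. So \eqref{young} holds, and \eqref{lower} follows from Lemmas \ref{nelson} and \ref{quad}.

Take a bump function $g_0\ge0$, supported in $|t|\le t_0/2$ and positive inside, with $|\hat g_0(y)|\le C\exp(-|y|^{2/3})$. Convolve it $m=\lceil\Lambda\rceil$ times with the uniform distribution on $|t|\le t_0/2m$. The result $g$ is supported in $|t|\le t_0$ and is uniformly close to $g_0$. Moreover, $|\hat g(y)|\le C\exp(-\Lambda-|y|^{2/3})$ for $|y|\ge C\Lambda$. Put
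\[
\Phi(t)=g(t)\,\e^{it(L_1+X_2')}u\,\e^{-itL}\Psi,\qquad\dd\nu(E)=\frac1{2\pi}\Bigl\|\int\e^{-iEt}\Phi(t)\,\dd t\Bigr\|^2\dd E .
\]
Write $u=\sum u_i\otimes\xi_i$, where $\xi_i$ is an eigenbasis of $X'$ with eigenvalues $x_i$. The $u_i$ are contractions localised near $\supp\theta$. Let $E<-C\Lambda$ and $y_i=x_i+|E|$. By domination and \eqref{kms}, the density of $\nu$ at $E$ is at most
\[
\e^\Lambda\sum_i\|\hat g(L+y_i)u_i\Omega\|^2\le C\e^\Lambda\sum_i\bigl(\e^{-\Lambda-(y_i/2)^{2/3}}+\e^{-\pi y_i/2}\bigr)^2 .
\]
By \eqref{count}, it follows that $\int_{E<0}|E|\,\dd\nu\le C\Lambda$.

The Fourier transform of $\nu$ is $s\mapsto\int\langle\Phi(t),\Phi(t+s)\rangle\dd t$. It is differentiable at $s=0$, since all operators involved preserve the form domains. Computing the derivative in two ways, we get
\[
\int g(t)^2\langle u^*(L_1+X_2')u-L\rangle_{\e^{-itL}\Psi}\,\dd t=\lim_{\delta\to0}\int\frac{E\,\dd\nu(E)}{1+\delta^2E^2}\ge-C\Lambda .
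\]
Combine this with \eqref{lower} and with $h(\sn^2)\ge-\eta H-C\log^n\frac1\eta$.
\end{proof}

\begin{proposition}\label{extend}
Let $J_1\Subset J$. Let $\rho$ be a functional on $\cM$ with $0\le\rho\le\e^\Lambda\rho_\Omega$ and $\|\rho\|\le1$. Then $\rho$ is given on $\cR(J_1)$ by a vector $\Psi\in\cH\otimes\mathcal K$ with $\langle H\rangle_\Psi\le C\Lambda$.
\end{proposition}

\begin{proof}
Choose $J_1\Subset J_2\Subset J_3\Subset J$. Take $\theta$ supported in $J$ and equal to $\frac\pi2$ near $\overline{J_3}$, fix $\eta$, and apply $u=B_{\theta,\eta}\iota$ to a vector representing $\rho$. On $\cR(J_3)$, the second field is then in the state $\rho$. Since $u^*F(H_2)u\in\cM$ for bounded $F$, its energy is at most $\e^\Lambda\langle H_2\rangle_{u\Omega}\le C\e^\Lambda$. We absorb the first field into $\mathcal K$.

It now suffices to prove the following statement, and to apply it twice. \emph{If $\Psi$ has energy $E$ and is $\Lambda$-dominated on $J_{l+1}$, then there is a vector with energy at most $C(\Lambda+\log^n(E+2))$ which agrees with $\Psi$ on $\cR(J_l)$.}

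Take $\eta=c/(E+2)$ and $J_l\Subset I'\Subset I\Subset J_{l+1}$. Let $\Theta$ be supported in $I$ and equal to $\frac\pi2$ near $\overline{I'}$. Choose finitely many $\theta_i$ as above, such that $w=\sum\sin^2\theta_i>0$ on $\supp\Theta$. For $g$ near the identity, $U(g)^*\Psi$ is $\Lambda$-dominated on $I$ and has energy at most $CE$.

Integrate Lemma \ref{passive} over such $g$. Each $h(\sin^2\theta_i)$ is positive up to the permitted error, and the Haar measure is invariant. Hence there is a $g$ near the identity with
\[
\langle h(w)\rangle_{U(g)^*\Psi}\le C(\Lambda+\log^n(E+2)).
\]
For $u=B_{\Theta,\eta}\iota$, Lemmas \ref{nelson}, \ref{quad} and \ref{split} give $u^*H_2u\le C(h(w)+\eta H+\log^n\frac1\eta)$. The second field in $(1\otimes U(g))\,u\,U(g)^*\Psi$ therefore has the required properties.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{conc}
Let $w\ge0$ be smooth and supported in $I$. There is a constant $z_0$, depending only on $w$ and $I$, with the following property. If $\Psi\in\bH$ has representatives which are $\Lambda$-dominated on $I$, then $\mathbf h(w)\le z_0$ on $\Psi$.
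\end{proposition}

\begin{proof}
By a partition of unity, we may assume that $\theta=\frac\pi2$ near $\supp w$. Let $u=B_\theta\iota$. On the range of $\iota$ we have $\mathbf H_2=0$. So Lemma \ref{split} $iii.)$ shows that $u$ intertwines $\mathbf L+\mathbf Y$ with $\mathbf L_1+\mathbf X_2$, where
\[
Y=\lambda\int N_k(\cs^{2n}+\sn^{2n}-1)\wick{\vp^{2n}},\qquad\mathbf Y\le0 .
\]
Let $F\in C_c((z,\infty))$, with $|F|\le1$. It follows that the function
\[
\Phi(t)=\e^{it\mathbf L_1}F(\mathbf X_2)u\,\e^{-it\mathbf L}\Psi=\e^{-it\mathbf X_2}F(\mathbf X_2)u\,\e^{it\mathbf Y}\Psi
\]
contains only frequencies $\e^{itE}$ with $E\le-z$.

Let $g$ be a Schwartz function such that $\hat g(E)=\int g(t)\e^{itE}\dd t$ has compact support in $(-\infty,-z/2)$. Put $g_\Lambda(t)=\Lambda g(\Lambda t)\e^{-\Lambda t^2/t_0^2}1_{|t|<t_0}$. Then $\int g\Phi$ is represented by
\[
\sum_iF(x_i/\Lambda)\int g_\Lambda(t)\,\sigma_t(u_i)\Psi\,\dd t\otimes\xi_i ,
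\]
where $\xi_i$ is now an eigenbasis of $X$. By \eqref{count}, the sum has $\e^{O(\sqrt\Lambda)}$ terms.

For $E\ge-z\Lambda/4$ we have $|\hat g_\Lambda(E)|\le C\Lambda\e^{-cz^2\Lambda}+C\e^{-\Lambda}$, with $c$ depending only on $t_0$. By domination and \eqref{kms}, each term of the sum has norm at most
\[
C\e^{\Lambda/2}\bigl(\Lambda\e^{-cz^2\Lambda}+\e^{-\Lambda}+\e^{-\pi z\Lambda/4}\bigr).
\]
If $z$ is large, depending only on $t_0$, then $\int g\Phi=0$ for all such $g$. Hence $\Phi=0$, that is, $\mathbf X_2\le z$ on $u\Psi$. Finally, $\mathbf h_2(w)\le C\mathbf X_2$, and $u$ intertwines $\mathbf h(w)$ with $\mathbf h_2(w)$.
\end{proof}

\section{A quantitative Reeh--Schlieder theorem}

We say that $\Phi\in\bH$ is \emph{reached from $\mathcal O$ at cost $\gamma>0$} if it is represented by vectors $b\Omega\doteq\sum_i\xi_i\otimes b_i\Omega$. Here the $\xi_i\in\mathcal K$ are orthonormal, $b_i\in\sA(\mathcal O)$, and $\|b\|\doteq\|\sum b_i^*b_i\|^{1/2}\le\e^{\gamma\Lambda}$.

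\begin{lemma}\label{move}
Let $g\in G$, and let $\mathcal O'$ be a neighbourhood of $g\mathcal O$. There is a constant $A\ge1$ with the following property. If $\mathbf H\le\gamma$ on $\Phi$, and $\Phi$ is reached from $\mathcal O$ at cost $\gamma$, then $\Phi$ is reached from $\mathcal O'$ at cost $A\gamma$.
\end{lemma}

\begin{proof}
The boost generators of the wedges containing a given $\mathcal O$ span the Lie algebra, and $G$ is connected. So $g$ is a finite product of boosts, each belonging to a wedge which contains the preceding image of $\mathcal O$. We may thus assume that $g=a_{t_1}$ and $\mathcal O\subset W_1$, and also that $\|\Phi\|\le1$.

Up to $o(1)$, the vector $\Phi_\Lambda$ has energy at most $\Lambda^{3/2}$. By \eqref{count}, we may project $\mathcal K$ onto a subspace of dimension $\e^{o(\Lambda)}$. Then $\|\e^{-\pi L}b\Omega\|\le\e^{2\gamma\Lambda}$, by \eqref{kms}.

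Suppose that $\Phi$ is not reached from $\mathcal O'$ at cost $A\gamma$. By the Hahn--Banach theorem, there are unit vectors $\Xi$ with $|\langle\Xi,\Phi\rangle|\ge\delta>0$, and with $|\langle\Xi,b'\Omega\rangle|\le2\e^{-A\gamma\Lambda}\|b'\|$ for all $b'$ localised in $\mathcal O'$.

The function $F(z)=\langle\Xi,\e^{izL}b\Omega\rangle$ is holomorphic for $0<\Im z<\pi$. It is bounded by $2$ on the real axis, by $\e^{2\gamma\Lambda}$ on the upper boundary, and by $2\e^{-(A-1)\gamma\Lambda}$ on a fixed interval around $t_1$. For $|z|\le1$, the harmonic measure of this interval is at least $c\,\Im z$. Hence
\[
|F(z/\Lambda)|\le2\exp\bigl(-(c(A-1)-1)\gamma\,\Im z\bigr),\qquad|z|\le\Lambda .
\]
In the limit, $t\mapsto\langle\Xi,\e^{it\mathbf L}\Phi\rangle$ therefore contains only frequencies $E\ge(c(A-1)-1)\gamma$. But $|\mathbf L|\le C\gamma$ on $\Phi$. For large $A$ the function vanishes, which contradicts $|\langle\Xi,\Phi\rangle|\ge\delta$.
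\end{proof}

\begin{proposition}\label{prepare}
Let $0\le\Theta\le\frac\pi2$ and $w\ge0$ be smooth, with $w=1$ near $\supp\Theta$. Let $I$ be any interval. There is a constant $A$ with the following property. If $\mathbf h(w)\le\gamma$ on $\Psi\in\bH$, where $\gamma>0$, then $B_\Theta(\Psi\otimes\Omega)$ is represented by vectors $\sum\xi_i\otimes b_i\Omega$, with $b_i\in\cR(I)$ acting on the second field and $\|b\|\le\e^{A\gamma\Lambda}$.
\end{proposition}

\begin{proof}
Write $\Theta=\theta_1+\dots+\theta_m$, with $\theta_j\ge0$ supported in short intervals $I_j$ of equal length. Put $\Phi_j=B_{\theta_1+\dots+\theta_j}(\Psi\otimes\Omega)$. Apply Lemma \ref{split} $iii.)$ to $Y=h_1(w)+H_2$. We have $\mathbf H_2\le\mathbf Y$ and $\mathbf Y^\theta\le C\mathbf Y$, and $\mathbf H_2=0$ on $\Psi\otimes\Omega$. Hence $\mathbf H_2\le C\gamma$ on every $\Phi_j$.

Regard the first field as part of $\mathcal K$. The vector $\Phi_0$ is reached from anywhere at any cost. If $\Phi_{j-1}$ is reached from a small neighbourhood of $I_j$, then so is $\Phi_j=B_{\theta_j}\Phi_{j-1}$, at the same cost. Lemma \ref{move}, with $g$ a rotation, moves the localisation to a small neighbourhood of $I_{j+1}$. In the last step, move it to a set $\mathcal O$ with $\sA(\mathcal O)\subset\cR(I)$. This is possible if the $I_j$ are short enough.
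\end{proof}

Take $\Theta\equiv\frac\pi2$, so that $B_\Theta$ exchanges the two fields up to a sign. We obtain:

\begin{corollary}\label{rs}
Let $I$ be an interval and $\delta>0$. For large $\Lambda$, every unit vector $\Psi\in\cH$ with $\langle H\rangle_\Psi\le\sqrt\Lambda$ is within $\delta$ of a vector $b\Omega$, with $b\in\cR(I)$ and $\|b\|\le\e^\Lambda$. In particular, $\Omega$ is cyclic for $\cR(I)$.
\end{corollary}

\section{Resonances}

By \eqref{contract}, $T_t\rho\doteq\rho\circ\sigma_t$, $t\ge0$, defines a semigroup on the predual $\cM_*$.

\begin{theorem}\label{key}
There is a $t_1$ with the following property. Let $\delta>0$, and let $\Lambda$ be large, depending on $\delta$. If $0\le\rho\le\e^\Lambda\rho_\Omega$ and $\|\rho\|\le1$, then $\|T_{t_1}\rho-\rho'\|\le\delta$ for some $0\le\rho'\le\e^{\Lambda/6}\rho_\Omega$.
\end{theorem}

\begin{proof}
It suffices to treat an arbitrary sequence $\rho_\Lambda$ along an ultrafilter. Choose $J_1\Subset J$ containing $\supp\chi$. By Propositions \ref{extend} and \ref{conc}, the sequence is given on $\cR(J_1)$ by some $\Psi\in\bH$ on which $\mathbf Z\le z_0$.

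Choose $\Theta$ equal to $\frac\pi2$ on $J_*$, and $w$ as in Proposition \ref{prepare}, both supported in $(-\frac\pi3,\frac\pi3)$. By Theorem \ref{red}, $\mathbf h(w)\le C\e^{-t/4}$ on $\e^{-itL}\Psi$. Apply Proposition \ref{prepare} with $I$ disjoint from $J$. For a sufficiently large $t$, independent of the sequence, $T_t\rho_\Lambda$ then agrees on $\cR(J_*)$, up to $o(1)$, with
\[
\sum_i\langle b_i\Omega,\cdot\;b_i\Omega\rangle\le\e^{\Lambda/6}\rho_\Omega,\qquad b_i\in\cM' .
\]
Finally, compose with a boost which maps $\cM$ into $\cR(J_*)$.
\end{proof}

For $b\in\cM'$ put $\rho_b\doteq\rho_\Omega(b\,\cdot)\in\cM_*$ and $\|\rho_b\|_\infty\doteq\|b\|$. These functionals are dense in $\cM_*$, and they include those with $0\le\rho\le C\rho_\Omega$. We have $T_t\rho_b=\rho_{\sigma_{-t}(b)}$. Let $\mathfrak B\subset\cM_*$ be the Banach space with norm
\[
\|\rho\|_{\mathfrak B}\doteq\inf\Bigl\{\sum_k\bigl(\|\rho_k\|\,\|\rho_k\|_\infty\bigr)^{1/2}\Bigm|\rho=\sum_k\rho_k\Bigr\}.
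\]
On $\mathfrak B$, the $T_t$ form a strongly continuous contraction semigroup.

\begin{theorem}\label{compact}
For large $t$, the operator $T_t$ is compact on $\mathfrak B$.
\end{theorem}

\begin{proof}
It suffices to show that the functionals $\ell^{-1/2}T_t\rho_b$, with $b=b^*$, $\|\rho_b\|\le1$, $\|b\|\le\ell$ and $\ell\ge1$, form a totally bounded set.

If $\ell$ stays bounded, they are totally bounded in $\cM_*$. This follows from Proposition \ref{extend} and \eqref{contract}, because $H$ has compact resolvent. They are also bounded for $\|\cdot\|_\infty$, and hence totally bounded in $\mathfrak B$. It remains to show that $\|T_t\rho_b\|_{\mathfrak B}=o(\ell^{1/2})$ as $\ell\to\infty$.

Let $\rho$ be the positive part of $\rho_b$, with support projection $p$. For $0\le a\le1$,
\[
\rho(a)=\rho_b(pa)\le\ell\rho_\Omega(a)^{1/2}\le\delta^2+(\ell/\delta)^2\rho_\Omega(a).
\]
So $\rho\le(\ell/\delta)^2\rho_\Omega+\nu$, with $\nu\ge0$ and $\|\nu\|\le\delta^2$. Let $\Psi$ and $\Xi$ be vectors representing $\rho$ and $\nu$. Then $\Psi=b_1\Omega+b_2\Xi$, with $b_1,b_2\in\cM'$, $\|b_1\|\le\ell/\delta$ and $\|b_2\|\le1$ (compare \cite{DaR}). Thus $\rho$ is within $3\delta$ of a positive functional dominated by $(\ell/\delta)^2\rho_\Omega$.

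Apply Theorem \ref{key} with $\e^\Lambda=\ell^3$, and treat the negative part in the same way. For large $\ell$ we get $T_t\rho_b=\rho'+\rho''$, with
\[
\|\rho'\|\le C,\quad\|\rho'\|_\infty\le C\ell^{1/2},\qquad\|\rho''\|\le C\delta,\quad\|\rho''\|_\infty\le C\ell .
\]
Hence $\|T_t\rho_b\|_{\mathfrak B}\le C(\ell^{1/4}+\delta^{1/2}\ell^{1/2})$, where $\delta$ is arbitrary.
\end{proof}

We recall the spectral theorem for eventually compact semigroups \cite[Section V.3]{EN}. The spectrum of the generator consists of eigenvalues $-\Delta$ of finite algebraic multiplicity, and only finitely many satisfy $\Re\Delta\le M$. If $\Pi_M$ is their spectral projection, then
\begin{equation}\label{expand}
\|T_t(1-\Pi_M)\|\le C_M\e^{-Mt}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
We first show that $\Omega$ is the only invariant vector; compare \cite{BB}. By the Howe--Moore theorem \cite{HM}, $U(a_t)$ converges weakly to the projection $E_0$ onto the $G$-invariant vectors. For $a\in\sA(W_1)$, let $a_\infty$ be a weak limit point of $\sigma_t(a)$, so that $a_\infty\Omega=E_0a\Omega$. If $g$ is a small rotation, then $\sigma_g(a_\infty)-a_\infty$ annihilates $\Omega$ and commutes with some $\cR(I)$. It vanishes by Corollary \ref{rs}. So $a_\infty$ is rotation invariant, and lies in $\sA(W_1)\cap\sA(W_1')=\mathbb C1$. Hence $E_0$ has rank one.

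Consequently $T_t\rho\to\rho(1)\rho_\Omega$ weakly for all $\rho\in\cM_*$. The only eigenvalue with $\Re\Delta=0$ is therefore the simple eigenvalue $0$. For $a\in\cM$ and $b\in\cM'$, statement $i.)$ is now \eqref{expand}. Statement $ii.)$ for $\cM$ follows by density.

Finally, let $\mathcal O\subset\Gamma^+(W_1)$. For large $t$, the arcs of the points of $a_t\mathcal O$ lie in $(-\frac\pi4,\frac\pi4)$, and they have a common point $\alpha$. For $y\in\Sigma\setminus J$ and $\beta\in A_y$, the wedge $W(\alpha,\beta)$ contains $a_t\mathcal O$, and its opposite contains $y$. Hence $\sigma_t(\sA(\mathcal O))\subset\cM$. By symmetry, $\sigma_{-t}(\sA(\widetilde{\mathcal O}))\subset\cM'$. A shift of $t$ completes the proof.
\end{proof}

\part{Harmonic Analysis}

\section{The representation of the Lorentz group}

By Bargmann's classification \cite{Ba}, an irreducible unitary representation of $G$ either has a unique rotation invariant vector, or belongs to the discrete series $D_k^\pm$, $k\ge1$. The former are the trivial representation, the complementary series and the principal series. The regular representation consists of the discrete series and the principal continuum, both with infinite multiplicity. Let $E$ be the projection onto the space $\cH^0$ of rotation invariant vectors.

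\subsection{Analytic vectors}
Fix an interval $I\Subset\Sigma\cap W_1$, and put $\mathcal O=\bigcup_{|s|\le2}a_s\overline I$. Define
\[
v(a)\doteq E\,\e^{-\pi L/2}a\Omega,\qquad\mathcal V\doteq\{v(a)\mid a\in\sA(\mathcal O)\}.
\]

\begin{lemma}\label{dense}
Let $\delta>0$. For large $\Lambda$, every unit vector $\Phi\in1_{H\le\sqrt\Lambda}\cH^0$ is within $\delta$ of some $v(a)$ with $\|a\|\le\e^{\Lambda^2}$. In particular, $\mathcal V$ is dense in $\cH^0$.
\end{lemma}

\begin{proof}
Take $b$ from Corollary \ref{rs}, and put
\[
a=\int_{-2}^2g(s)\sigma_s(b)\,\dd s,\qquad g(s)=\frac\Lambda{2\sqrt\pi}\,\e^{\Lambda^2(\pi/2-is)^2/4}.
\]
Then $\int_{\mathbb R}g(s)\e^{isx}\dd s=\e^{\pi x/2-x^2/\Lambda^2}$ and $\int_{|s|>2}|g|\le\e^{-\Lambda^2/3}$. Hence $\e^{-\pi L/2}a\Omega=\e^{-L^2/\Lambda^2}b\Omega+o(1)$. This is close to $\Phi$, since $\|L\Phi\|\le C\sqrt\Lambda$.
\end{proof}

\begin{lemma}\label{holder}
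For $a\in\sA(\mathcal O)$ and $k\in\mathbb N$, there are $a_k\in\cM$ and $b_k\in\cM'$, of norm at most $C\e^{Ck}\|a\|$, such that
\[
\|a_k\Omega-v(a)\|+\|b_k^*\Omega-v(a)\|\le\e^{-k}\|a\|.
\]
\end{lemma}

\begin{proof}
Let $\|a\|=1$ and $\Psi=\e^{-\pi L/2}a\Omega$. Let $n_\pm$ be the unipotent subgroups with $a_tn_\pm(s)a_{-t}=n_\pm(\e^{\pm t}s)$. For small real $s$ we have $n_\pm(s)\mathcal O\subset W_1$. So, for $t$ near $i\pi/2$ and $x$ real,
\[
U(n_\pm(x))\,\e^{itL}\,U(n_\pm(s))\,a\Omega
\]
has norm at most one. Pair this with vectors of compact spectrum for $n_\pm$, and continue from real $t$. This identifies it as $U(n_\pm(y))\e^{itL}a\Omega$ with $y=x+\e^{\pm t}s$, and shows that it is holomorphic in $(y,t)$.

Hence $\langle\Psi,U(n_-(y')n_+(y)a_t)\Psi\rangle$ has a bounded holomorphic extension to a fixed neighbourhood of $0$. These are analytic coordinates on $G$. Restricting to the rotations $R(\alpha)$, we see that the Fourier components of $\Psi$ decay exponentially. So $\alpha\mapsto U(R(\alpha))\Psi$ is bounded and holomorphic in a fixed strip.

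Let $\Xi$ be a unit vector, and let $\epsilon$ be the supremum of $|\langle\Xi,a'\Omega\rangle|$ over the unit ball of $\cM$. For small $\alpha$, and for $t$ in a suitable real interval, we have $\sigma_{R(\alpha)}\sigma_t(a)\in\cM$. The two-constants theorem in $t$ gives $|\langle\Xi,U(R(\alpha))\Psi\rangle|\le\epsilon^{c}$ for small $\alpha$. The same theorem in $\alpha$ gives the bound $C\epsilon^{c'}$ for all $\alpha$. Thus $|\langle\Xi,v(a)\rangle|\le C\epsilon^{c'}$, and the Hahn--Banach theorem provides $a_k$. Rotation by $\pi$ provides $b_k^*$.
\end{proof}

\begin{proposition}\label{decay}
There is a subspace $\mathcal V_0\subset\mathcal V$ of finite codimension such that
\[
|\langle v,U(a_t)v\rangle|\le C\e^{-t}\|a\|^2,\qquad v=v(a)\in\mathcal V_0,\quad t\ge0 .
\]
\end{proposition}

\begin{proof}
We first show that, for all $M$ and all $0<\vartheta<1$,
\begin{equation}\label{interp}
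|\rho(a')|\le C\|\rho\|\,\|a'\|^{1-\vartheta}\|a'\Omega\|^\vartheta,\qquad\|\Pi_M\rho_b\|\le C\|b\|^{1-\vartheta}\|b^*\Omega\|^\vartheta ,
\end{equation}
where $\rho\in{\rm Ran}\,\Pi_M$, $a'\in\cM$ and $b\in\cM'$.

Take $M'\gg M$. The map $b\mapsto\Pi_{M'}\rho_b$ is onto a finite dimensional space, and $T_t^{-1}$ has norm at most $C\e^{(M+1)t}$ on ${\rm Ran}\,\Pi_M$. So $\rho=T_t\Pi_{M'}\rho_b$ for some $b$ with $\|b\|\le C\e^{(M+1)t}\|\rho\|$. By \eqref{expand},
\[
|\rho(a')|\le C\e^{(M+1)t}\|\rho\|\bigl(\|a'\Omega\|+\e^{-M't}\|a'\|\bigr).
\]
Similarly, $\|T_t\Pi_{M'}\rho_b\|\le\|b^*\Omega\|+C\e^{-M't}\|b\|$ for arbitrary $b$; to this we apply $T_t^{-1}\Pi_M$. Optimising in $t$ gives \eqref{interp}.

Now take $a_k$ and $b_k$ from Lemma \ref{holder}, with $\|a\|=1$, and take $\vartheta$ close to $1$. By \eqref{interp}, $\rho(a_k)$ and $\Pi_M\rho_{b_k}$ converge at the rate $\e^{-k/2}$. The limit of $\rho(a_k)$ depends only on $v$, and linearly so. Let $\mathcal V_0$ be the subspace on which it vanishes for all $\rho\in{\rm Ran}\,\Pi_1$. With $k=\lceil2t\rceil$,
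\[
\langle v,U(a_t)v\rangle=(T_t\Pi_M\rho_{b_k})(a_k)+O(\e^{-k})+O(\e^{2Ck-Mt}).
\]
For large $M$, the errors are $O(\e^{-t})$. The eigenvalues with $1<\Re\Delta\le M$ contribute $O(\e^{-t})$, since their coefficients are bounded. For $v\in\mathcal V_0$, the remaining ones contribute $O(\e^{-k/2})$.
\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem \ref{B}]
We proceed in three steps.

$i.)$ \emph{The exceptional part.} Let $\cH_{\rm reg}$ be the largest invariant subspace which embeds into a multiple of $L^2(G)$. The Haar measure has radial density $\sinh t$. So, for $v\in\mathcal V_0$, the positive definite function $\langle v,U(\cdot)v\rangle$ is square integrable. By Godement's theorem \cite[13.8.6]{Di}, the cyclic representation generated by $v$ is contained in $L^2(G)$. Thus $\mathcal V_0\subset\cH_{\rm reg}$.

Since $\mathcal V$ is dense in $\cH^0$, the space $\cH^0\cap\cH_{\rm reg}^\perp$ has finite dimension. Moreover, $\cH_{\rm reg}^\perp$ contains no discrete series. It is therefore a finite sum of irreducible representations, among which the trivial one occurs once.

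$ii.)$ \emph{The principal continuum.} Write
\[
\cH^0\cap\cH_{\rm reg}=\int_{\nu>0}^\oplus\mathcal K_\nu\,\nu\tanh(\pi\nu)\,\dd\nu ,
\]
where the Casimir operator equals $\frac14+\nu^2$. Let $\phi_\nu$ be the spherical function; it satisfies $|\phi_\nu(t)|\le C(1+t)\e^{-t/2}$. For $v,v'\in\mathcal V_0$, the Mehler--Fock inversion formula reads
\begin{equation}\label{mf}
\langle v(\nu),v'(\nu)\rangle=\int_0^\infty\langle v,U(a_t)v'\rangle\,\phi_\nu(t)\sinh t\,\dd t .
\end{equation}
The right hand side is real analytic in $\nu$, and so are the Gram determinants. Hence either $\dim\mathcal K_\nu=\infty$ almost everywhere, or all Gram matrices \eqref{mf} have rank at most some fixed $m$. We exclude the second case.

Consider the Fock vectors $\prod_{k=1}^l(a_k^*a_{-k}^*)^{p_k}1$, with $p_k<p$. They span a subspace of $\cH^0$ of dimension $p^l$, on which $H\le C_lp^n$. So the dimension of $1_{H\le\sqrt\Lambda}\cH^0$ grows faster than any power of $\Lambda$. Choose $D=\lceil\Lambda^9\rceil$ orthonormal vectors $\Phi_i$ in this space, and approximate each within $\frac18$ by a vector $v_i$ from Lemma \ref{dense}.

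The map $x\mapsto\sum x_i(v_i-\Phi_i)$ has squared Hilbert--Schmidt norm at most $D/64$. Hence it has norm at most $\frac14$ on a subspace of dimension at least $3D/4$. The corresponding vectors $v=\sum x_iv_i$ which lie in $\mathcal V_0$ form a space $V$ of dimension at least $D/2$.

For $v\in V$, Proposition \ref{decay} and the bound on $\phi_\nu$ give
\[
|\langle v,U(a_t)v\rangle|\le\min\bigl(\e^{3\Lambda^2-t},\,C(1+t)\e^{-t/2}\bigr)\|v\|^2 .
\]
Splitting \eqref{mf} at $t=8\Lambda^2$, we find $\|v(\nu)\|^2\le C\Lambda^6\|v\|^2$. On the span of the $\Phi_i$, the mean of the Casimir operator is $O(\Lambda)$. So at least half of the spectral mass of each $v\in V$ lies in $\nu\le\Lambda$. The map $v\mapsto v(\nu)$ has rank at most $m$. Summing over an orthonormal basis of $V$, we obtain
\[
\tfrac14\Lambda^9\le\int_0^\Lambda Cm\Lambda^6\,\nu\,\dd\nu\le Cm\Lambda^8 .
\]
This is false for large $\Lambda$.

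$iii.)$ \emph{The discrete series.} We return to the time-zero circle. Since $\mu=1$, the free one-particle representation is a principal series, which we realise on $L^2(S^1)$. The group $G$ acts freely and properly on $5$-tuples of distinct points, with a two-dimensional quotient. Choose a small open set $\mathcal D$ in this quotient, whose images under the permutations are disjoint. The symmetric wave functions supported over these images form a copy of $L^2(G)\otimes L^2(\mathcal D)$. Shrinking $\mathcal D$, we find on their support a smooth symmetric $G$-invariant function $\phi$, none of whose five partial derivatives vanishes.

Let $F$ be a unit lowest weight vector of type $D_k^+$ in this copy. Then so is $F_m=\e^{im\phi}F$. By the Riemann--Lebesgue lemma, any compact operator acting on one of the five variables sends $F_m$ to zero as $m\to\infty$. Thus $F_m$ is asymptotically orthogonal, in each variable, to any fixed finite set of modes.

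Put $\Psi_m=a^*(F_m)\Omega$, and write a boost generator as $L_\circ+V$. By Lemma \ref{vac}, $\Omega$ lies in $\mathscr D(V)$, and hence $L_\circ\Omega=-V\Omega$. Therefore
\[
(L_\circ+V)\Psi_m=a^*(L_\circ F_m)\Omega+[V,a^*(F_m)]\Omega .
\]
Approximate $\Omega$, and the square integrable kernels of $V$, by finitely many modes. The number operator estimates then show that the last term tends to zero, that $\|\Psi_m\|^2\to5!$, and that $\Psi_m\to0$ weakly.

Thus the $\Psi_m$ have weight $k$, and $L_-\Psi_m\to0$ for the lowering operator $L_-$. On vectors of weight $k$, the operator $L_-^*L_-$ equals the Casimir operator plus $k(k-1)$. It vanishes on $D_k^+$. By $i.)$, it is bounded away from zero on all other components of $U$. Since $\Psi_m\to0$ weakly, its kernel has infinite dimension. So $D_k^+$ has infinite multiplicity, and likewise $D_k^-$.

By $ii.)$ and $iii.)$, $\cH_{\rm reg}\cong\bigoplus_{\mathbb N}L^2(G)$.
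\end{proof}

\end{document}
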